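\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering for weak null quasilinear waves]{The scattering operator and blow-up at infinity\\ for weak null quasilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
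We study small solutions of $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ in $3+1$ dimensions, a class which contains $-\partial_t^2u+(1+u)\Delta u=0$. We prove global existence and modified scattering for Cauchy data that may decay more slowly than $|x|^{-1}$, with an asymptotic formula valid in the whole of space-time. Conversely, every small scattering datum with the corresponding slow decay is attained by exactly one small solution. This closes the gap between the known forward and backward results and yields an injective scattering operator. When the null condition fails, we also find the exact growth exponents of the Sobolev norms of every nonzero small solution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the large time behavior of small solutions of
\begin{equation}\label{eq}
P(u):=g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0,\qquad (t,x)\in\R\times\R^3,
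\end{equation}
where $g^{\alpha\beta}$ is smooth and symmetric and $g(0)=\mathrm{diag}(-1,1,1,1)$. The model case is
\begin{equation}\label{model}
-\partial_t^2u+(1+u)\Delta u=0.
\end{equation}
We ask which asymptotic behaviors occur, and whether they determine the solution.

\subsubsection*{Background and earlier asymptotic results}
Quadratic wave equations in three space dimensions can blow up for arbitrarily small data, as shown by John \cite{J2}. The null condition of Klainerman \cite{Kl} and Christodoulou \cite{Ch} prevents this. For \eqref{eq} the null condition is the vanishing of
\[
\kappa(\omega):=\tfrac12(g^{\alpha\beta})'(0)\,\hat\omega_\alpha\hat\omega_\beta,\qquad \hat\omega=(-1,\omega),\quad\omega\in\Sp,
\]
whereas $\kappa=1/2$ for \eqref{model}. The ansatz $u\approx r^{-1}\cU(t,q,\omega)$, with $x=r\omega$ and $q=r-t$, leads to H\"ormander's asymptotic equation \cite{Ho}
\begin{equation}\label{asy}
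t\partial_t\partial_q\cU+\kappa\,\cU\,\partial_q^2\cU=0 .
\end{equation}
Its solutions are global and grow at most polynomially, so \eqref{eq} satisfies the weak null condition of Lindblad and Rodnianski \cite{LR1}. Global existence for small $C_0^\infty$ data is due to Lindblad \cite{L1,L2} and Alinhac \cite{Al}; see also Keir \cite{Ke}.

Starting from the bounds of \cite{L2}, Deng and Pusateri \cite{DP} showed for \eqref{model} that $\partial u$ is described by a shifted solution of \eqref{asy}. Their result holds for $|q|\lesssim t^{\gamma/10}$, with error $t^{-1-\gamma/30}$ and $\gamma=1/90$. For \eqref{eq} with $C_0^\infty$ data of size $\e$, Yu \cite{Y2} then constructed a scattering datum $A(a,\omega)=O(\e\jb a^{-1+C\e})$ and approximated $u$ near the light cone with error $t^{-2+C\e}\jb q$. In \cite{Y4} he approximated $u$ inside the cone by a free wave, with error $t^{C\e}\jb q^{-2}$. Luk, Oh and Yu \cite{LOY} computed the late time tail for the same data. The last two papers also show that a solution which decays too fast is zero.

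In the opposite direction, Yu constructed solutions with prescribed $A\in C_0^\infty$ in \cite{Y1}. In \cite{Y3} he allowed $A=O(|a|^{-\gamma_\pm})$ as $a\to\pm\infty$, with $\gamma_->2$ and $\gamma_+>1$.

\subsubsection*{The remaining gap and our results}
These forward and backward theorems cannot be composed. If $\kappa\not\equiv0$, then by \cite{Y4} no nonzero small solution with $C_0^\infty$ data has a scattering datum that decays as fast as \cite{Y3} requires. The mismatch is pointed out in \cite[Remark 1.1]{Y3}, where it is asked whether $\gamma_->1$ would suffice. In addition, the rigidity theorems of \cite{Y4,LOY} compare a solution only with zero.

We solve both problems in classes that are large enough to match. Informally, for small $\delta>0$:
\begin{itemize}
\item[(a)] small Cauchy data with $u(0,x)=O(\jb x^{-1+\delta})$ give global solutions, which scatter;
\item[(b)] every small scattering datum with $A=O(\jb a^{-1+\delta})$, that is $\gamma_\pm=1-\delta$, comes from such Cauchy data;
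\item[(c)] two solutions with the same asymptotics coincide;
\item[(d)] if $\kappa\not\equiv0$, every nonzero solution has polynomially growing Sobolev norms, with exponents given by the extreme values of $\kappa A$.
\end{itemize}
The precise statements are Theorems \ref{T1}--\ref{T4}. The proofs use none of the global results quoted above.

\subsubsection*{Plan of the paper}
Section \ref{S2} defines the asymptotic profile, states the theorems and outlines the argument. Section \ref{S3} collects the estimates common to all the proofs. The forward problem is solved in Section \ref{S4} and the backward problem in Section \ref{S5}. The growth exponents are computed in Section \ref{S6}.

\section{Set up and main results}\label{S2}

\subsection{Notation}
Dividing \eqref{eq} by $-g^{00}$ does not change $\kappa$, so we assume $g^{00}=-1$. We write $P(u)=\Box u+H(u)\partial^2u$, with $\Box=-\partial_0^2+\Delta$ and $H(0)=0$. Set
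\[
\jb s=1+|s|,\qquad s_\pm=\max(\pm s,0),\qquad \tau=1+2t+r,\qquad \cW=\{t\ge1,\ |q|\le t/2\}.
\]
Unless stated otherwise, $t\ge0$. Fix a smooth cutoff $\chi=\chi_1(t)\chi_2(q/t)$, supported in the interior of $\cW$ and equal to $1$ on $\cW'=\{t\ge2,\ |q|\le t/4\}$. Outside $\cW'$ we have $\jb q\approx\tau$.

The symbols $\partial$ and $\partial_\alpha$ denote Cartesian space-time derivatives. For a function written in the variables $(t,q,\omega)$, the derivative $\partial_t$ is taken at fixed $(q,\omega)$.

Let $Z$ range over the translations $\partial_\alpha$ and the homogeneous fields, namely the rotations $\Omega$, the boosts $\Omega_{0i}=t\partial_i+x_i\partial_0$ and the scaling $S=t\partial_0+x\cdot\nabla$. We write $f=O_n(M)$ if $f\in C^n$ and $|Z^If|\lesssim M$ for all words $I$ of length $|I|\le n$. For functions of $(t,q,\omega)\in[1,\infty)\times\R\times\Sp$ the same symbol refers to the fields $\Gamma\in\{t\partial_t,\partial_q,q\partial_q,\Omega\}$, and likewise when the second variable is called $a$ or $\rho$. The two meanings agree in $\cW$, where each family is a combination of the other with coefficients that are $O_n(1)$ for all $n$. We recall the standard facts
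\begin{align}
f=O_{n+1}(M)&\ \Longrightarrow\ \partial f=O_n(M\jb q^{-1}),\label{Z1}\\
f=O_{n+k}(M)&\ \Longrightarrow\ r\partial^\alpha f=\hat\omega^\alpha\partial_q^k(rf)+O_n(M\jb q^{1-k})\quad\text{in }\cW,\quad |\alpha|=k\ge1.\label{Z2}
\end{align}
We also use the classical local theory \cite[Chapter 6]{Ho}: local existence in Sobolev spaces, continuation while the $C^2$ norm stays small, uniqueness, and finite speed of propagation.

The parameters are chosen in the order $N$, $\delta$, $\e$. The letter $C$ denotes constants that depend only on $N$, while implicit constants may depend on $N,\delta,g$. The auxiliary exponents $\sigma,\eta\ge\delta$ are multiples of $\delta$ by factors depending only on $N$, so they are as small as we wish. In Section \ref{S3} the constants $C$ do not depend on these factors.

\subsection{Scattering data and the asymptotic profile}

\begin{definition}
We let $\cD(N,\delta,\e)$ be the set of Cauchy data $(u_0,u_1)\in C^{N+1}\times C^N$ with
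\[
|\nabla^ku_0|\le\e\jb x^{-1-k+\delta}\quad(k\le N+1),\qquad |\nabla^ku_1|\le\e\jb x^{-2-k+\delta}\quad(k\le N).
\]
We let $\cA(N,\delta,\e)$ be the set of scattering data $(A,d)\in C^N(\R\times\Sp)\times C^N(\Sp)$ with
\[
|\partial_a^j\Omega^kA(a,\omega)|\le\e\jb a^{-1-j+\delta},\qquad|\Omega^kd(\omega)|\le\e\qquad(j+k\le N).
\]
\end{definition}

To a scattering datum we associate the free wave
\begin{equation}\label{defL}
L(t,x)=\frac1{2\pi}\int_{\Sp}A(x\cdot\theta-t,\theta)\,d\theta,\qquad \Lambda(t,\omega)=tL(t,t\omega).
\end{equation}
For $t\ge1$, omitting $\omega$ from the notation, we define the shift $D$ by
\begin{equation}\label{defB}
B(t)=\Lambda(t)+\int_{-\infty}^0A\,(t^{\kappa A}-1)\,da,\qquad D(t)=d+\kappa\int_1^tB(s)\frac{ds}s,
\end{equation}
and the asymptotic profile $\cU$ by
\begin{equation}\label{defU}
z(t,a)=D(t)+\int_0^at^{\kappa A}\,da',\qquad \cU(t,z(t,a))=B(t)+\int_0^aA\,t^{\kappa A}\,da'.
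\end{equation}
The map $z(t,\cdot)$ is a diffeomorphism of $\R$. Since $t\partial_tz=\kappa\,\cU\circ z$ and $\cU_q\circ z=A$, the profile solves \eqref{asy} exactly. Finally we set
\begin{equation}\label{defuA}
V=\cU-\Lambda-\int_0^qA\,da,\qquad u_{A,d}=L+\frac{\chi V}r .
\end{equation}
We say that $u$ \emph{scatters to} $(A,d)$ if $\|\partial(u-u_{A,d})(t)\|_{L^2}=O(t^{-1/4})$ as $t\to\infty$. Two scattering data are \emph{equivalent} if $u_{A',d'}$ scatters to $(A,d)$. In that case $A'$ is a translate of $A$ in $a$ for each $\omega$; see Proposition \ref{gauge}.

\subsection{Statements}
For each $N\ge20$ there are constants $K\ge1$ and $\delta_0>0$, depending only on $N$, such that the following theorems hold for $0<\delta\le\delta_0$ and $0<\e\le\e_0(N,\delta,g)$. The constant $C_*$ depends on $N,\delta,g$. We denote the advanced solution of the wave equation by
\[
\Box_+^{-1}F(t,x)=-\frac1{4\pi}\int_{\R^3}F(t+|y|,x+y)\frac{dy}{|y|}.
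\]

\begin{theorem}[Global existence and asymptotics]\label{T1}
For Cauchy data in $\cD(N,\delta,\e)$, equation \eqref{eq} has a unique global solution, and $u=O_{N-5}(\e\tau^{-1+K\delta})$. It scatters to some $(A,d)\in\cA(N-10,K\delta,C_*\e)$. More precisely,
\begin{equation}\label{T1a}
ru-\cU=O_{N-12}(\e t^{-1+K\delta}\jb q)\quad\text{in }\cW,
\end{equation}
and in all of $[0,\infty)\times\R^3$ we have
\begin{align}
u&=u_{A,d}+O_{N-10}(\e\tau^{-2+K\delta}\jb{q_+}),\label{T1b}\\
u&=u_{A,d}-\Box_+^{-1}P(u_{A,d})+O(\e\tau^{-2+K\delta}).\label{T1c}
\end{align}
\end{theorem}

\begin{theorem}[Scattering from infinity]\label{T2}
For every $(A,d)\in\cA(N,\delta,\e)$ there is a solution $u=O_{N-9}(\e\tau^{-1+K\delta})$ of \eqref{eq} on $[0,\infty)\times\R^3$ with
\[
u-u_{A,d}=O_{N-9}(\e\tau^{-3/2+K\delta}\jb{q_+}^{1/2}),\qquad\|\partial(u-u_{A,d})(t)\|_{L^2}\lesssim\e\jb t^{-1/2+K\delta}.
\]
Its Cauchy data belong to $\cD(N-10,K\delta,C_*\e)$.
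\end{theorem}

\begin{theorem}[Uniqueness from infinity]\label{T3}
Let $u,u'=O_7(\e\tau^{-1+\delta})$ solve \eqref{eq} on $[0,\infty)\times\R^3$. If $\|\partial(u-u')(t)\|_{L^2}=O(t^{-K\delta})$ as $t\to\infty$, then $u=u'$.
\end{theorem}

After decreasing $\delta_0$ and $\e_0$, Theorem \ref{T3} applies to the solutions of Theorems \ref{T1} and \ref{T2}, with $(K\delta,C_*\e)$ in place of $(\delta,\e)$. Two such solutions are therefore equal if and only if their scattering data are equivalent. Applying Theorem \ref{T2} to the time reversed equation, and then Theorem \ref{T1}, we obtain the following.

\begin{corollary}[The scattering operator]
Let $N\ge30$, and let $\delta$ and then $\e$ be small enough. For each datum in $\cA(N,\delta,\e)$ there is a solution of \eqref{eq} on $\R^{1+3}$ which scatters to it as $t\to-\infty$, and to a datum in $\cA(N-20,C\delta,C_*\e)$ as $t\to+\infty$. The resulting map between equivalence classes is well defined and injective.
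\end{corollary}

\begin{theorem}[Blow-up at infinity]\label{T4}
Assume $\kappa\not\equiv0$. Let $u\not\equiv0$ and $A$ be as in Theorem \ref{T1}, and put $\lambda_\pm=\sup(\pm\kappa A)\ge0$. Then $\lambda_++\lambda_->0$. As $t\to\infty$ we have, for $1\le k\le N-13$,
\[
\|\partial u(t)\|_{L^2}=t^{\frac12\lambda_++o(1)},\qquad
\|\partial^{k+1}u(t)\|_{L^2}=t^{(k-\frac12)\lambda_-+o(1)},\qquad
\|\partial^{k+1}u(t)\|_{L^\infty}=t^{-1+k\lambda_-+o(1)}.
\]
If $\kappa$ does not change sign and $|u_0|+\jb x(|\nabla u_0|+|u_1|)=O(\jb x^{-2})$, then both $\lambda_+$ and $\lambda_-$ are positive.
\end{theorem}

Some remarks on these statements follow.
\begin{itemize}
\item[-] Theorem \ref{T1} covers the Schwartz data of \cite{DP}. By \eqref{T1a}, the error in $\partial u$ is $O(t^{-2+K\delta})$ throughout $|q|\le t/2$, and the shift is an explicit function of the scattering datum.
\item[-] For $C_0^\infty$ data, an estimate of the form \eqref{T1a} was proved in \cite{Y2} for $|q|\lesssim t^\gamma$, $\gamma<1$, and the free wave \eqref{defL} was found in \cite{Y4}. Inside the cone, \eqref{T1b} replaces the errors $t^{-2}\jb q$ and $\jb q^{-2}$ of those papers by $t^{-2}$, up to small powers of $t$. For such data the exponents in Theorem \ref{T4} could also be extracted from \cite{Y2}, and their positivity is related to the rigidity results of \cite{Y4,LOY}.
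\item[-] Theorem \ref{T3} is false without a rate. If $\kappa A\le0$ and $\kappa A\not\equiv0$, the solution in Theorem \ref{T2} is nonzero, but the computation in Section \ref{S6} shows that its energy tends to zero.
\item[-] Each direction loses ten derivatives and a constant factor in $\delta$, and $\delta$ must be small. We do not claim a bijection between two fixed Banach spaces.
\end{itemize}

\subsection{Main ideas of the proof}\

\smallskip
\emph{Step 1: One energy estimate for both time directions.} Following Alinhac \cite{Al} and Lindblad \cite{L2}, we use weights that depend on an approximate optical function $\rho$. The exponential factor in our weight, the associated Poincar\'e inequality and the ordering of the commutators come from \cite{L2}. Power weights outside the cone were used for the forward problem in \cite{LR2}, and inside the cone for the backward problem in \cite{LS1,Y3}. We add a factor $\tau^{\mp p}$. Forward in time it admits slowly decaying data. Backward in time it gives the spatial decay needed to return to $\cD$.

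\smallskip
\emph{Step 2: Closing the forward estimate.} An energy growth $t^\eta$ causes a pointwise loss $t^{C\eta}$. This loss matters only for $|q|\le t^{10\eta}$, and it is absent at the outer edge of this layer. Integrating across the layer in characteristic coordinates reduces it to $t^{C\delta+C\eta^2}$.

\smallskip
\emph{Step 3: Determining the shift.} Formula \eqref{defU} solves \eqref{asy} for any function $B$. The normalizations $\cU(t,\pm\infty)=0$ of \cite{Y1,Y2} are not available, because $A$ is not integrable. The choice \eqref{defB} matches $\cU$ to the free wave $L$ inside the cone; a related matching for semilinear problems appears in \cite{LS2}. It gives $P(u_{A,d})$ an extra factor $\jb{q_-}^{-1}$, which compensates for the backward weight. Kirchhoff's formula shows that every forward solution makes this same choice.

\section{Auxiliary bounds}\label{S3}

\subsection{Linear waves}
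For $\delta\le\sigma\le1/2$ we have, by treating $r\le\jb t/2$ and $r\ge\jb t/2$ separately,
\begin{equation}\label{elem}
\frac1r\int_{-t-r}^{r-t}\jb s^{-1+\sigma}ds\lesssim\tau^{-1+\sigma}.
\end{equation}
The next lemma uses the comparison with radial functions introduced by John \cite{J1}.

\begin{lemma}\label{lin}
\emph{(a)} A free wave whose data satisfy $|f_0|+\jb x(|\nabla f_0|+|f_1|)\lesssim\jb x^{-1+\sigma}$ is $O(\tau^{-1+\sigma})$.

\emph{(b)} If $f$ has zero data and $\Box f=O(\tau^{-2+\sigma}\jb q^{-1}\jb{q_+}^{-1})$, then $f=O(\tau^{-1+\sigma+\delta}\jb{q_+}^{-1})$.

\emph{(c)} Let $b\ge\delta$. If $F=O(\tau^{-2-b}\jb q^{-1})$, then $\Box_+^{-1}F=O(\tau^{-1-b+\delta})$. The same holds with hypothesis and conclusion restricted to $r\le t$.

\emph{(d)} If $\|f(T)\|_{L^\infty}+T\|\partial f(T)\|_{L^\infty}\to0$ as $T\to\infty$, then $f=\Box_+^{-1}\Box f$ wherever the integral converges absolutely.
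\end{lemma}

\begin{proof}
The mean of $\phi(|y|)$ over $|y-x|=s$ is $(2rs)^{-1}\int_{|r-s|}^{r+s}r'\phi(r')\,dr'$. With Kirchhoff's formula and \eqref{elem} this gives (a). In the null variables $v=t'+r'$ and $s=r'-t'$, it bounds the Duhamel integrals in (b) and (c) respectively by
\[
\frac1r\int_{|q|}^{t+r}\jb v^{-1+\sigma}dv\int_q^{t+r}\frac{ds}{\jb s\jb{s_+}}
\qquad\text{and}\qquad
\frac1r\int_{t+r}^\infty\jb v^{-1-b}dv\int_{-t-r}^{q}\frac{ds}{\jb s}.
\]
Both claims follow from \eqref{elem}. In the second integral only $s\le q$ occurs, which gives the restricted version of (c). For (d), solve backward from time $T$ and let $T\to\infty$.
\end{proof}

\begin{lemma}\label{free}
If $(A,d)\in\cA(n,\sigma,\e)$ with $n\ge4$, then $\Box L=0$, $L=O_n(\e\tau^{-1+\sigma})$, and
\begin{equation}\label{Lexp}
rL=\Lambda+\int_0^qA\,da+O_{n-2}(\e t^{-1+\sigma}\jb q)\quad\text{in }\cW.
\end{equation}
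\end{lemma}

\begin{proof}
The function $L$ is a superposition of plane waves. Applying $\partial_\alpha$, $S$, $\Omega$, $\Omega_{0i}$ to $L$ amounts to applying
\[
\hat\theta_\alpha\partial_a,\qquad a\partial_a,\qquad\Omega,\qquad-a\theta_i\partial_a+(\nabla_{\Sp})_i-2\theta_i
\]
to $A$; the last two follow by integration by parts on $\Sp$. Thus \eqref{elem} gives the bound on $L$.

In $\cW$ the function $F=rL$ satisfies $2\partial_t\partial_qF=(\partial_t^2-r^{-2}\Delta_\omega)F=O_{n-2}(\e t^{-2+\sigma})$. Hence $\partial_qF$ has a limit as $t\to\infty$, and differs from it by $O_{n-2}(\e t^{-1+\sigma})$. To find the limit, note that $\partial_qF=-r\partial_0L+O(t^{-1+\sigma})$. Moreover, $-r\partial_0L$ is the integral over $a\in[-t-r,q]$ of the mean of $A_a(a,\cdot)$ on the circle $\{x\cdot\theta-t=a\}$. These circles shrink to $\omega$, so the limit is $A(q,\omega)$ by dominated convergence. Integrating from $q=0$ gives \eqref{Lexp}.
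\end{proof}

\subsection{The wave zone and the profile}
If $f=O_n(\e t^{-1+\sigma})$ in $\cW$ and $F=rf$, then
\begin{equation}\label{red}
\begin{split}
r\Box f&=2\partial_t\partial_qF+(r^{-2}\Delta_\omega-\partial_t^2)F,\\
rH(f)\partial^2f&=2\kappa t^{-1}F\partial_q^2F+O_{n-2}(\e^2t^{-2+3\sigma}\jb q^{-1}).
\end{split}
\end{equation}
The second line follows from \eqref{Z2}, the bound $\partial_q^2F=O_{n-2}(\e t^\sigma\jb q^{-2})$, and the expansion $H(f)=g'(0)F/t+O_n(\e t^{-2+2\sigma}\jb q)$.

We will change variables by means of the following pointwise statement.

\begin{lemma}\label{comp}
Suppose that $z(t,a,\omega)-a=O_n(\e t^\sigma)$. If $f=O_n(t^c\jb q^b)$ with $|b|\le2$, then $f\circ z=O_n(t^{c+C\sigma}\jb a^b)$. If also $z_a\gtrsim t^{-\sigma}$, then the inverse $\rho$ of $z(t,\cdot,\omega)$ satisfies $\rho-q=O_n(\e t^{C\sigma})$.
\end{lemma}

\begin{proof}
We have $t^{-\sigma}\lesssim\jb z/\jb a\lesssim t^\sigma$. In the chain rule each factor $a$ comes with a derivative $\partial_q$ on $f$, which gains $\jb z^{-1}$. This proves the first claim. The second follows by induction on the order from
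\[
\rho_q-1=-\frac{z_a-1}{z_a}\circ\rho,\qquad\Gamma\rho=-\frac{\Gamma z}{z_a}\circ\rho\quad\text{for }\Gamma=t\partial_t,\ \Omega.\qedhere
\]
\end{proof}

In the next lemma the function $B$ is not yet fixed.

\begin{lemma}\label{prof}
Let $(A,0)\in\cA(n,\sigma,\e)$, and let $\wt B,\wt D=O_n(\e t^\sigma)$ be functions of $(t,\omega)$ with $t\partial_t\wt D=\kappa\wt B$. Define $\wt z,\wt\cU$ by \eqref{defU} with $\wt B,\wt D$ in place of $B,D$, and put
\[
\beta=\wt B-\int_{-\infty}^0A(t^{\kappa A}-1)\,da,\qquad\wt V=\wt\cU-\beta-\int_0^qA\,da .
\]
Then $\wt\cU=O_n(\e t^{C\sigma})$ and $\wt V=O_n(\e t^{C\sigma}\jb{q_-}^{-1})$ for $|q|\le3t/4$. Moreover, if $f=O_n(\e\tau^{-1+\sigma})$ and $rf-\wt\cU=O_n(\e t^{-1+\sigma}\jb q)$ in $\cW$, then
\begin{equation}\label{proferr}
\Box(\chi\wt V/r)+H(f)\partial^2f=O_{n-2}(\e\tau^{-3+C\sigma}\jb{q_-}^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
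For small $\e$ we have $t^{\kappa A}-1=O_n(\e t^\delta\jb a^{-1+\sigma})$ and $\wt z_a\ge t^{-\delta}$. So $\wt z-a=O_n(\e t^{2\sigma})$ on $|a|\le t$, and the image of this interval contains $|q|\le3t/4$. By the definitions,
\[
\wt V(t,\wt z(t,a))=\int_{-\infty}^aA(t^{\kappa A}-1)\,da'-\int_a^{\wt z(t,a)}A\,da'.
\]
Both terms are $O_n(\e t^{C\sigma}\jb{a_-}^{-1})$ for $|a|\le t$. Lemma \ref{comp} gives the bound on $\wt V$, and the bound on $\wt\cU$ follows.

Since $\wt\cU$ solves \eqref{asy} and $\partial_t\partial_q\wt V=\partial_t\partial_q\wt\cU$, the first line of \eqref{red} gives
\[
r\Box(\wt V/r)=-2\kappa t^{-1}\wt\cU\,\wt\cU_{qq}+O_{n-2}(\e t^{-2+C\sigma}\jb{q_-}^{-1}).
\]
In the second line of \eqref{red}, replacing $F$ by $\wt\cU$ costs $O_{n-2}(\e^2t^{-2+C\sigma}\jb q^{-1})$. Adding the two proves \eqref{proferr} in $\cW'$. Elsewhere $\jb q\approx\tau$, and each of the two terms in \eqref{proferr} obeys the bound by \eqref{Z1}.
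\end{proof}

The choice \eqref{defB} corresponds to $\beta=\Lambda$. Let $(A,d)\in\cA(n,\sigma,\e)$. Lemmas \ref{free} and \ref{prof} give the first two bounds below, and then \eqref{proferr} with $f=u_{A,d}$ gives the third:
\begin{equation}\label{app}
\begin{gathered}
u_{A,d}=O_n(\e\tau^{-1+C\sigma}),\qquad ru_{A,d}-\cU=O_{n-2}(\e t^{-1+C\sigma}\jb q)\ \text{ in }\cW,\\
P(u_{A,d})=O_{n-4}(\e\tau^{-3+C\sigma}\jb{q_-}^{-1}).
\end{gathered}
\end{equation}

\subsection{Characteristics}

\begin{definition}
A pair $(u,\rho)$ is \emph{$\sigma$-adapted} on a time interval if $\rho-q$ is $C^2$ and supported in $\cW$, and
\begin{gather}
|\rho-q|\le\tfrac12|q|+\jb t^\sigma,\label{A0}\\
0<\rho_r\le-2\partial_0\rho,\qquad|\rho_{rr}|\lesssim\e\log(2+t)\jb\rho^{-7/4}\rho_r^2,\label{A1}\\
|g^{\alpha\beta}(u)\partial_\alpha\rho\,\partial_\beta\rho|\lesssim\e\jb t^{-5/4}\jb\rho\rho_r,\label{A2}\\
|u|\lesssim\e,\qquad|\partial u|\lesssim\e\jb t^{-1},\qquad|\partial^2u|\lesssim\e\jb t^{-1}\rho_r\jb\rho^{-7/4}.\label{A3}
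\end{gather}
\end{definition}

Let $n\ge4$, and assume that for $0\le t<T$
\begin{equation}\label{hyp}
u=O_n(\e\tau^{-1+\sigma}),\qquad P(u)=O_{n-2}(\e\tau^{-3+\sigma}).
\end{equation}
Put $U=\chi ru$, extended by zero to all $q\in\R$. Define $z(t,\rho,\omega)$ and $Y$ by
\begin{equation}\label{flow}
t\partial_tz=\kappa U(t,z,\omega),\qquad z(1,\rho,\omega)=\rho,\qquad Y=U_q\circ z .
\end{equation}
Then $z=\rho$ for $|\rho|\ge t/2$. We let $\rho(t,x)$ be the inverse function, given by $z(t,\rho,\omega)=q$, and set $\rho=q$ for $t\le1$.

\begin{proposition}\label{char}
Under the assumption \eqref{hyp} the following hold.

\emph{(a)} $|z-\rho|\lesssim\e t^\sigma$ and $t^{-\delta}\le z_\rho\le t^\delta$.

\emph{(b)} Let $\delta\le\sigma'\le\sigma$. If $U=O_n(\e t^{\sigma'})$ along an initial segment of a characteristic, then $z-\rho$ and $U\circ z$ are $O_n(\e t^{C\sigma'})$ along that segment. This always applies with $\sigma'=\sigma$.

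\emph{(c)} $t\partial_tY$ is $O_{n-2}(\e t^{-1+C\sigma})$ and vanishes for $t\le2|\rho|$. Moreover
\[
Y=O_{n-2}(\e\jb\rho^{-1+C\sigma}),\qquad\log z_\rho=\kappa\int_1^tY\frac{ds}s=O_{n-2}(\e\log(2+t)\jb\rho^{-1+C\sigma}).
\]

\emph{(d)} The pair $(u,\rho)$ is $\sigma$-adapted. So is $(u+w,\rho)$ on any time interval where $w=O_2(\e\tau^{-4/3}\jb q^{1/2})$.
\end{proposition}

\begin{proof}
The function $\mathcal R=t\partial_t\partial_qU+\kappa UU_{qq}$ is supported in $\cW$ and is $O_{n-2}(\e t^{-1+3\sigma})$. In $\cW'$ this follows from \eqref{red}, and in $\cW\setminus\cW'$ both terms of $\mathcal R$ have this size. Now $t\partial_tY=\mathcal R\circ z$ vanishes for $t\le2|\rho|$, and $Y=0$ at $t=1$. Hence $|Y|\lesssim\e$. Since $t\partial_t\log z_\rho=\kappa Y$, we obtain (a).

For (b), let $y=z-\rho$. It vanishes near $t=1$ and solves $t\partial_ty=\kappa U(t,\rho+y,\omega)$, so $|y|\lesssim\e t^{\sigma'}$ on the segment. Suppose the derivatives of $y$ of order less than $|I|$ have been estimated there. The chain rule, used as in Lemma \ref{comp}, gives
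\[
t\partial_t\Gamma^Iy=\kappa Y\,\Gamma^Iy+O(\e t^{C\sigma'}).
\]
As $|\kappa Y|\le\delta/2$, Gronwall's inequality completes the induction. The bound on $U\circ z$ follows from Lemma \ref{comp}. The same lemma bounds $\mathcal R\circ z$, and integration from $t=\max(1,2|\rho|)$ gives (c).

We turn to (d). By (a), the quantities $\rho_r$ and $\jb\rho/\jb q$ and their inverses are $O(\jb t^\sigma)$, and \eqref{A0} holds. In $\cW$ we have
\[
\partial_0\rho=-(1+\kappa U/t)\rho_r,\qquad\nabla\rho=\omega\rho_r+O(\e t^{-1+C\sigma}),\qquad\rho_{rr}=-\rho_r^2\,\partial_\rho\log z_\rho,
\]
where the error in $\nabla\rho$ is orthogonal to $\omega$. This gives \eqref{A1}, and also
\[
g^{\alpha\beta}(u)\partial_\alpha\rho\,\partial_\beta\rho=2\kappa\rho_r^2(u-U/t)+O(\e t^{-2+C\sigma})=O(\e t^{-2+C\sigma}\jb q).
\]
Outside $\cW$ the left side is $O(|u|)=O(\e\tau^{-2+\sigma}\jb q)$. Thus \eqref{A2} holds. In $\cW'$, \eqref{Z2} gives
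\[
r|\partial u|\lesssim|Y|+\e t^{-1+\sigma},\qquad r|\partial^2u|\lesssim\rho_r|Y_\rho|+\e t^{-1+\sigma}\jb q^{-1},
\]
and \eqref{A3} follows from (c). Outside $\cW'$ it follows from \eqref{Z1}.

Finally, adding $w$ changes the left side of \eqref{A2} by $O(\e\tau^{-4/3+C\sigma}\jb q^{1/2})$. We also have $|\partial w|\lesssim\e\tau^{-4/3}$ and $|\partial^2w|\lesssim\e\tau^{-13/12}\jb q^{-7/4}$. So \eqref{A2} and \eqref{A3} persist.
\end{proof}

\subsection{Weighted energy estimates}
In this subsection the sign $+$ refers to evolution forward in time, and the sign $-$ to evolution backward. Fix $0\le p\le1$, and set
\begin{gather*}
R=\jb t/4,\qquad\varpi=\jb{q_\pm}^{1+\delta}\tau^{\mp p},\\
\|w(t)\|_\pm=\|\varpi^{1/2}\partial w\|_{L^2}+R^{-1}\|\varpi^{1/2}w\|_{L^2(r\le R)}.
\end{gather*}
For $\rho$ as in \eqref{A0}--\eqref{A1} we also use the weight
\[
W=\jb{\rho_\pm}^{1+\delta}\tau^{\mp p}e^{\pm\nu h(\rho)},\qquad\nu=\delta\log(2+t),\qquad h(\rho)=\int_{-\infty}^\rho\jb s^{-7/4}ds\le3 .
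\]
By \eqref{A0},
\begin{equation}\label{Wcomp}
\jb t^{-C\sigma}\lesssim W/\varpi\lesssim\jb t^{C\sigma}.
\end{equation}
On $r\le R$ we have $\rho=q$ and $\jb q\approx R$. There $W\approx R^{-p}$ for the sign $+$, and $W\approx R^{1+\delta+p}$ for the sign $-$.

\begin{lemma}\label{hardy}
Fix $t,\omega$, let $w\to0$ as $r\to\infty$, and put
\[
\mathsf e=\int_0^\infty|w_r|^2Wr^2dr,\qquad\mathsf m=R^{-2}\int_0^R|w|^2Wr^2dr.
\]
Then
\begin{equation}\label{trace}
r^2|w|^2W\rho_r\lesssim\jb\rho(\mathsf e+\mathsf m)\qquad\text{for }r\ge R,
\end{equation}
and $\mathsf m\lesssim\mathsf e$ for the sign $+$. The same holds with $(q,\varpi)$ in place of $(\rho,W)$.
\end{lemma}

\begin{proof}
By \eqref{A1}, for small $\e$ the function $\mu=\rho_re^{\pm\nu h(\rho)}$ is nondecreasing in $r$ for the sign $+$, and nonincreasing for the sign $-$. Note that $\tau\approx r$ for $r\ge R$.

For the sign $+$, the Cauchy--Schwarz inequality gives
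\[
|w(r)|^2\le\mathsf e\int_r^\infty\frac{dr'}{Wr'^2}\lesssim\frac{\mathsf e\,\tau^p}{r^2\mu(r)}\int_\rho^\infty\frac{ds}{\jb{s_+}^{1+\delta}}\lesssim\frac{\mathsf e\jb\rho}{r^2W\rho_r}.
\]
Then $\mathsf m\lesssim\mathsf e$ follows from $\int_0^R|w|^2r^2dr\lesssim R^2\int_0^R|w_r|^2r^2dr+R^3|w(R)|^2$.

For the sign $-$ and $R\le r\le8R$, we obtain in the same way
\[
|w(r)-w(R)|^2\lesssim\frac{\mathsf e}{r^2\tau^p\mu(r)}\int_{-\infty}^\rho\frac{ds}{\jb{s_-}^{1+\delta}}\lesssim\frac{\mathsf e\jb\rho}{r^2W\rho_r}.
\]
Sobolev's inequality on $[R/2,R]$ gives $|w(R)|^2\lesssim R^{-2-\delta-p}(\mathsf e+\mathsf m)$. Since $\mu(r)\le\mu(R)\le1$ and $\jb{\rho_-}\lesssim R$, we have $r^2W\rho_r\lesssim R^{2+\delta+p}\jb\rho$, and \eqref{trace} follows. For $r\ge8R$ we have $\rho=q\approx r$ and $W\approx r^pe^{-\nu h(\infty)}$, and we integrate from infinity.

The last statement is the case $\rho=q$, $\nu=0$ of this proof.
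\end{proof}

Integrating \eqref{trace}, and using the term $\mathsf m$ on $r\le R$, we get
\begin{equation}\label{poin}
\big\|W^{1/2}\rho_r\jb\rho^{-7/4}w\big\|_{L^2}^2\lesssim\int_{\Sp}(\mathsf e+\mathsf m)\,d\omega,\qquad
\big\|\varpi^{1/2}\tau^{-\delta}\jb q^{-1}w\big\|_{L^2}\lesssim\|w\|_\pm .
\end{equation}
We also have the pointwise bound
\begin{equation}\label{pt}
|w|\lesssim\tau^{-1}\jb q^{1/2}\varpi^{-1/2}\sum_{|I|\le2}\|Z^Iw\|_\pm .
\end{equation}
For $r\ge R$ this is \eqref{trace} combined with Sobolev's inequality on $\Sp$. For $r\le R$ it is the rescaled Sobolev inequality on the ball combined with \eqref{Z1}.

\begin{lemma}\label{energy}
Let $(u,\rho)$ be $\sigma$-adapted. Let $w$ be vector valued and compactly supported in $x$, with
\begin{equation}\label{lineq}
|g^{\alpha\beta}(u)\partial_\alpha\partial_\beta w|\lesssim\e\jb t^{-1}\big(|\partial w|+\rho_r\jb\rho^{-7/4}|w|\big)+|F|.
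\end{equation}
Then, for $\pm(t-t_0)\ge0$,
\[
\|w(t)\|_\pm\lesssim\jb{t+t_0}^{C\sigma}\|w(t_0)\|_\pm+\Big|\int_{t_0}^t\jb{t+s}^{C\sigma}\|\varpi^{1/2}F(s)\|_{L^2}\,ds\Big|.
\]
For the sign $-$ and $p=0$, compact support may be replaced by $w=O_2(\tau^{-3/4})$.
\end{lemma}

\begin{proof}
Let $Q^\alpha=-2g^{\alpha\beta}\partial_\beta w\cdot\partial_0w+\delta_0^\alpha g^{\beta\gamma}\partial_\beta w\cdot\partial_\gamma w$, where $\delta^\alpha_0$ is the Kronecker symbol. Then
\[
Q^0=|\partial_0w|^2+g^{ij}\partial_iw\cdot\partial_jw,\qquad
\partial_\alpha Q^\alpha=-2g^{\alpha\beta}\partial_\alpha\partial_\beta w\cdot\partial_0w+O(|\partial u||\partial w|^2).
\]
For a covector $\xi$ with $\xi_0<0$, maximizing over $\nabla w$ gives
\[
Q^\alpha\xi_\alpha\le|\xi_0|^{-1}g^{\alpha\beta}\xi_\alpha\xi_\beta\,|\partial_0w|^2.
\]
With $\xi=-d\tau$ this shows $Q^\alpha\partial_\alpha\tau\ge0$. With $\xi=d\rho$ and \eqref{A1}--\eqref{A2} it shows $(Q^\alpha\partial_\alpha\rho)_+\lesssim\e\jb t^{-5/4}\jb\rho Q^0$. Since $0\le\pm\partial_\rho\log W\lesssim\log(2+t)\jb\rho^{-1}$, we find
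\[
\pm Q^\alpha\partial_\alpha W\le(3\delta+O(\e))\jb t^{-1}Q^0W .
\]
Let $E^2=\int Q^0W\,dx$ and $M^2\approx\int\mathsf m\,d\omega$. Integrate $\partial_\alpha(Q^\alpha W)$ in $x$. Under either assumption on $w$ there is no flux at infinity, and \eqref{poin} gives
\[
\pm E'\le\jb t^{-1}\big(2\delta E+O(\e)M\big)+O(1)\|W^{1/2}F\|_{L^2}.
\]

For the sign $+$ we have $M\lesssim E$, and we put $X=E$. For the sign $-$ we may take
\[
M=R^{1+(\delta+p)/2}\|w(t,Ry)\|_{L^2(|y|\le1)}.
\]
The power of $R$ increases with $t$, and $|\frac d{dt}w(t,Ry)|\lesssim|\partial w|(t,Ry)$. Hence $-M'\le O(1)\jb t^{-1}E$. We put $X=E+cM$, with $c>0$ small and independent of $\e$.

In both cases, for small $\e$,
\[
\pm X'\le4\delta\jb t^{-1}X+O(1)\|W^{1/2}F\|_{L^2}.
\]
The lemma follows from Gronwall's inequality and \eqref{Wcomp}.
\end{proof}

We now commute with the vector fields. Write $\cE_n(t)=\sum_{|I|\le n}\|Z^Iw(t)\|_\pm$.

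\begin{proposition}\label{comm}
Let $\delta\le\sigma\le\eta$ and $m=\lfloor n/2\rfloor+2$. Let $w$ be compactly supported in $x$ and solve $P(v+w)-P(v)=F$ on a time interval. Assume that on this interval:
\begin{itemize}
\item[(i)] $(v+w,\rho)$ is $\sigma$-adapted, $v$ satisfies \eqref{A3}, and $v=O_{n+2}(\e\tau^{-1+\sigma})$;
\item[(ii)] $\cE_n(t)\lesssim\e\jb t^\eta$ and $w=O_m(\e\tau^{-1+5\eta})$;
\item[(iii)] $w=O_m(\e\tau^{-1+\sigma})$ for $|q|\le\jb t^{10\eta}$.
\end{itemize}
Then, for $\pm(t-t_0)\ge0$,
\[
\cE_n(t)\lesssim\jb{t+t_0}^{C\sigma}\cE_n(t_0)+\Big|\int_{t_0}^t\jb{t+s}^{C\sigma}\Big(\e^2\jb s^{-1-3\eta}+\sum_{|I|\le n}\|\varpi^{1/2}Z^IF\|_{L^2}\Big)ds\Big|.
\]
\end{proposition}

\begin{proof}
The \emph{type} of a word is the pair formed by its length and its number of homogeneous letters. Types are ordered lexicographically. With $u=v+w$ the equation reads
\[
\Box w+H(u)\partial^2w+w\,\Phi(v,w)\partial^2v=F,
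\]
where $\Phi$ is smooth. The commutators $[Z,\Box]$ and $[Z,\partial]$ are constant combinations of $\Box$ and of $\partial$ respectively, and they vanish when $Z$ is a translation. Hence $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta Z^Iw$ is a combination, with bounded coefficients, of terms $Z^JF$ with $|J|\le|I|$ and of products
\begin{align}
&Z^{J_1}u\cdots Z^{J_l}u\;\partial^2Z^Jw,&&l\ge1,\quad J\ne I,\label{t1}\\
&Z^{J_0}w\;Z^{J_1}f_1\cdots Z^{J_l}f_l\;\partial^2Z^Jv,&&l\ge0,\quad f_i\in\{v,w\}.\label{t2}
\end{align}
Here $J$ and the $J_i$ are disjoint subwords of $I$, which together contain all its translations.

\emph{Principal terms.} Suppose that in \eqref{t1} the word $J$ is $I$ with one translation removed. Then one factor is $\partial u$, so the term is $O(\e\jb t^{-1}|\partial(\partial Z^Jw)|)$, and $\partial Z^J$ has the same type as $I$. In the other terms substitute $u=v+w$. A term containing the factor $Z^Iw$ is $O((|\partial^2u|+|\partial^2v|)|Z^Iw|)$. By \eqref{A3}, both kinds of terms are allowed in \eqref{lineq} for the vector of all $Z^Iw$ of a given type.

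\emph{Remaining terms.} In each of them select a factor involving $w$ whose word is longest. It is either $Z^{J'}w$ with $|J'|<|I|$, or $\partial^2Z^Jw$ with $\partial Z^J$ of lower type than $I$. The other factors involving $w$ carry at most $n/2$ letters, so all the other factors obey pointwise bounds.

For $|q|\le\jb t^{10\eta}$, by (i), (iii) and \eqref{Z1}, the term is bounded by a multiple of
\[
\e\tau^{-1+\sigma}\big(\jb q^{-2}|Z^{J'}w|+|\partial^2Z^Jw|\big).
\]
By \eqref{poin}, its norm in $L^2(\varpi\,dx)$ is $\lesssim\e\jb t^{-1+2\sigma}$ times the sum of $\|Z^{I'}w\|_\pm$ over the words $I'$ of lower type.

For $|q|\ge\jb t^{10\eta}$, by (ii) and \eqref{Z1}, the term is bounded by a multiple of
\[
\e\tau^{-1+5\eta}\jb q^{-1}\sum_{|I'|\le n}\big(\jb q^{-1}|Z^{I'}w|+|\partial Z^{I'}w|\big).
\]
Its weighted norm is $\lesssim\e\jb t^{-1-5\eta+\delta}\cE_n\lesssim\e^2\jb t^{-1-3\eta}$.

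Now apply Lemma \ref{energy} to each type in increasing order, inserting the bounds already obtained for the lower types. By Fubini's theorem, each step only increases the constant $C$ in the exponent. The number of steps depends only on $n$.
\end{proof}

\section{Proof of Theorem \ref{T1}: The Forward Problem}\label{S4}

\subsection{Global existence}\label{S41}
Cutting off and mollifying the data changes their bounds by at most a constant factor. It therefore suffices to prove, for $C_0^\infty$ data, bounds that do not depend on the support. The general case then follows from the Arzel\`a--Ascoli theorem, with the loss of one derivative.

We take the sign $+$, $p=4\delta$, $v=0$ and $w=u$. The equation gives $|\partial^\alpha u(0,x)|\lesssim\e\jb x^{-1-|\alpha|+\delta}$ for $|\alpha|\le N+1$. Since $\varpi=\jb x^{1-3\delta}$ at $t=0$, we have $\cE_N(0)\lesssim\e$.

Let $\eta=K_0\delta$, where $K_0=K_0(N)\ge2$ is chosen below, and let $\delta$ be so small that $\eta^2\le\delta$. In this subsection the constants $C$ are independent of $K_0$. Put $\e_1=\e^{3/4}$, and assume that on $[0,T)$
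\begin{equation}\label{boot}
\cE_N(t)\le\e_1\jb t^\eta .
\end{equation}

\emph{Step 1: Rough decay.} By \eqref{pt}, $u=O_{N-2}(\e_1\tau^{-1+2\eta}\jb{q_-}^{1/2})$. The equation and \eqref{Z1} then give $\Box u=O_{N-4}(\e_1^2\tau^{-2+4\eta}\jb q^{-1}\jb{q_+}^{-1})$. Applying Lemma \ref{lin}(a),(b) to $Z^Iu$, we obtain
\begin{equation}\label{rough}
u=O_{N-4}\big(\e\tau^{-1+\delta}+\e_1^2\tau^{-1+5\eta}\jb{q_+}^{-1}\big).
\end{equation}
Since $\e_1^2\le\e$, Proposition \ref{char} applies with $n=N-4$ and $\sigma=5\eta$. Moreover, $U=O_{N-4}(\e t^\delta)$ for $q\ge t^{10\eta}$.

\smallskip
\emph{Step 2: Improved bounds near the cone.} Fix $t\ge1$ and let $\rho_*=3t^{10\eta}$. By Proposition \ref{char}(a), the characteristic with label $\rho_*$ stays in $q\ge s^{10\eta}$ at all times $s\le t$. Part (b) with $\sigma'=\delta$ shows that $z-\rho$ and $U\circ z$ are $O_{N-4}(\e t^{C\delta})$ at $(t,\rho_*)$. By part (c), their $\rho$ derivatives satisfy
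\[
z_\rho-1,\quad Yz_\rho\ =\ O_{N-6}(\e t^{2\delta}\jb\rho^{-1+C\eta}).
\]
Integrating in $\rho$ from $\rho_*$, we find that for $|\rho|\le\rho_*$
\[
z-\rho,\quad U\circ z\ =\ O_{N-6}(\e t^{C\delta+C\eta^2})=O_{N-6}(\e t^{C\delta}).
\]
All points with $|q|\le\jb t^{10\eta}$ have labels $|\rho|\le\rho_*$. Lemma \ref{comp} thus gives a constant $C_1$, independent of $K_0$, such that
\[
u=O_{N-6}(\e\tau^{-1+C_1\delta}),\qquad|\rho-q|\le\jb t^{C_1\delta}\qquad\text{for }|q|\le\jb t^{10\eta}.
\]
Here we used that $\chi=1$ in this region for large $t$, while \eqref{rough} suffices for bounded $t$. For $|q|\ge\jb t^{10\eta}$ we have $|\rho-q|\le|q|/2$ by part (a). Hence $(u,\rho)$ is $C_1\delta$-adapted.

\smallskip
\emph{Step 3: Conclusion.} Take $K_0\ge C_1$. Since $\lfloor N/2\rfloor+2\le N-6$, Proposition \ref{comm} applies with $n=N$, $\sigma=C_1\delta$, $F=0$, and $\e_1$ in place of $\e$. It gives
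\[
\cE_N(t)\lesssim(\e+\e_1^2)\jb t^{CC_1\delta}.
\]
If $K_0\ge CC_1$ and $\e$ is small, this improves \eqref{boot} by a factor $1/2$. The solution is therefore global and satisfies \eqref{rough}. For general data we obtain $u=O_{N-5}(\e\tau^{-1+5\eta})$.

\subsection{The scattering datum}
From now on $C$ may depend on $K_0$. Let $n=N-7$, and let $U,z,Y$ be as in \eqref{flow}. By Proposition \ref{char}(c), $Y$ has a limit $Y_\infty(\rho,\omega)$ as $t\to\infty$, and
\[
Y_\infty=O_n(\e\jb\rho^{-1+C\delta}),\qquad Y-Y_\infty=O_n(\e(t+|\rho|)^{-1+C\delta}).
\]
Consequently
\[
\log z_\rho=\kappa Y_\infty\log t+\ell+O_n(\e t^{-1+C\delta}),\qquad\ell:=\kappa\int_1^\infty(Y-Y_\infty)\frac{ds}s=O_n(\e\jb\rho^{-1+C\delta}).
\]
We remove $\ell$ by passing to the label $a=\int_0^\rho e^\ell\,d\rho'$, a normalization also used in \cite{Y2}. This substitution is independent of time, with $a_\rho\approx1$ and $a-\rho=O_n(\e\jb\rho^{C\delta})$, so it preserves the bounds above. Define
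\[
A(a,\omega)=Y_\infty(\rho,\omega)=O_n(\e\jb a^{-1+C\delta}).
\]
In the new label,
\begin{equation}\label{za}
z_a=t^{\kappa A}+O_n(\e t^{-1+C\delta}),\qquad\partial_a(U\circ z)=Yz_a=A\,t^{\kappa A}+O_n(\e t^{-1+C\delta}).
\end{equation}

Put $\wt D(t)=z(t,0)$ and $\wt B(t)=U(t,\wt D(t))$. These functions are $O_n(\e t^{C\delta})$, and they satisfy $t\partial_t\wt D=\kappa\wt B$ and $\wt D(1)=0$. Let $\wt z,\wt\cU,\beta,\wt V$ be as in Lemma \ref{prof}. Integrating \eqref{za} from $a=0$ shows that $z-\wt z$ and $U\circ z-\wt\cU\circ\wt z$ are $O_n(\e t^{-1+C\delta}\jb a)$. For $|a|\le t$ the same bound holds for
\[
U\circ z-U\circ\wt z=(z-\wt z)\int_0^1U_q\big(t,\wt z+s(z-\wt z)\big)\,ds,
\]
by Lemma \ref{comp}. We subtract and compose with the inverse of $\wt z$. Since $ru-U$ vanishes in $\cW'$, this gives
\begin{equation}\label{near}
ru-\wt\cU=O_n(\e t^{-1+C\delta}\jb q)\quad\text{in }\cW.
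\end{equation}

\subsection{The shift and the global formula}
Let $w=u-L-\chi\wt V/r$, so that $w=O_n(\e\tau^{-1+C\delta})$. By \eqref{near} and \eqref{proferr},
\[
\Box w=O_{n-2}(\e\tau^{-3+C\delta}\jb{q_-}^{-1}).
\]
By \eqref{near} and \eqref{Lexp},
\begin{equation}\label{rw}
rw=\beta-\Lambda+O_{n-2}(\e t^{-1+C\delta}\jb q)\quad\text{in }\cW.
\end{equation}
The function $\beta-\Lambda$ does not depend on $q$. Hence $\partial w=O_{n-3}(\e\tau^{-2+C\delta})$ everywhere, by \eqref{Z2} in $\cW$ and by \eqref{Z1} outside $\cW$. Lemma \ref{lin}(c),(d), applied to $Z^Iw$, now gives
\[
w=O_{n-3}(\e\tau^{-2+C\delta})\qquad\text{for }r\le t .
\]
Comparing this with \eqref{rw} at $q=0$, we obtain the matching condition
\begin{equation}\label{match}
\wt B-B=\beta-\Lambda=O_{n-3}(\e t^{-1+C\delta}).
\end{equation}
Inserting \eqref{match} in \eqref{rw} shows that $w=O_{n-3}(\e\tau^{-2+C\delta}\jb{q_+})$ everywhere.

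Define $d=\kappa\int_1^\infty(\wt B-B)\,ds/s$. Since $n-3=N-10$, we have $(A,d)\in\cA(N-10,C\delta,C_*\e)$. Moreover $\wt D-D=O_{n-3}(\e t^{-1+C\delta})$, and therefore
\[
V-\wt V=\wt\cU(t,q+\wt D-D)-\wt\cU(t,q)=O_{n-3}(\e t^{-1+C\delta})\quad\text{in }\cW.
\]
This proves \eqref{T1b}. Together with \eqref{app} it gives \eqref{T1a}. It also gives $\partial(u-u_{A,d})=O(\e\tau^{-2+C\delta})$, so $u$ scatters to $(A,d)$.

Finally, by \eqref{T1b} and \eqref{Z1},
\[
\Box(u-u_{A,d})+P(u_{A,d})=H(u_{A,d})\partial^2u_{A,d}-H(u)\partial^2u=O(\e^2\tau^{-3+C\delta}\jb q^{-1}).
\]
The integral $\Box_+^{-1}P(u_{A,d})$ converges absolutely by \eqref{app}, so Lemma \ref{lin}(c),(d) yields \eqref{T1c}. \qed

\section{Proof of Theorems \ref{T2} and \ref{T3}: The Backward Problem}\label{S5}

\subsection{Proof of Theorem \ref{T2}}
Let $v=u_{A,d}$. By \eqref{app} there is $\sigma=C\delta$ such that
\[
v=O_N(\e\tau^{-1+\sigma}),\qquad P(v)=O_{N-4}(\e\tau^{-3+\sigma}\jb{q_-}^{-1}).
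\]
Let $\rho$ be the function associated with $v$ in Proposition \ref{char}. We take the sign $-$, $n=N-6$ and $p=1-\eta$, where $\eta$ is a large multiple of $\sigma$.

As in \cite{LS1,Y1}, we solve backward from a large time $T$. Let $\zeta\in C_0^\infty(\R^{1+3})$ be supported in the open unit ball and equal to $1$ near the origin. Consider
\[
P(v+w)-P(v)=F:=-\zeta(t/T,x/T)\,P(v),\qquad w=0\quad\text{for }t\ge T .
\]
The local theory gives a solution in $H^{n+2}$ with compact support in $x$. Since $\varpi^{1/2}\le\jb{q_-}\tau^{(1-\eta)/2}$, we have, uniformly in $T$,
\begin{equation}\label{source}
\sum_{|I|\le n}\|\varpi^{1/2}Z^IF(t)\|_{L^2}\lesssim\e\|\tau^{-5/2-\eta/2+\sigma}\|_{L^2}\lesssim\e\jb t^{-1-\eta/2+\sigma}.
\end{equation}

Assume that $\cE_n(t)\le\e_1=\e^{3/4}$ on $[t_1,T]$. Then \eqref{pt} gives
\begin{equation}\label{wpt}
w=O_{n-2}(\e_1\tau^{-3/2+\eta/2}\jb{q_+}^{1/2}).
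\end{equation}
With $\e_1$ in place of $\e$, Proposition \ref{char}(d) shows that $(v+w,\rho)$ is $\sigma$-adapted. The remaining hypotheses of Proposition \ref{comm} follow from \eqref{wpt}, as $\lfloor n/2\rfloor+2\le n-2$. Using \eqref{source}, we conclude that
\[
\cE_n(t)\lesssim\int_t^\infty\jb s^{C\sigma}\big(\e_1^2\jb s^{-1-3\eta}+\e\jb s^{-1-\eta/2+\sigma}\big)\,ds\lesssim\e,
\]
provided $\eta\ge4(C+1)\sigma$. This improves the assumption. Hence $w$ exists on $[0,T]$, with $\cE_n\lesssim\e$, and \eqref{wpt} holds with $\e$ in place of $\e_1$.

As $T\to\infty$, a subsequence converges in $C^{n-3}_{\mathrm{loc}}$. The limit $w$ satisfies $P(v+w)=0$, the bound \eqref{wpt} with $\e$ at order $n-3=N-9$, and $\|\partial w(t)\|_{L^2}\lesssim\e\jb t^{-(1-\eta)/2}$. Thus $u=v+w$ has the stated decay. The claim on its Cauchy data follows from \eqref{Z1} at $t=0$. \qed

\subsection{Proof of Theorem \ref{T3}}
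The norm $\|\cdot\|_-$ is much stronger than the energy norm inside the cone. We first show that decay of the energy forces the additional decay that it requires. In this lemma the implicit constants depend on $w$.

\begin{lemma}\label{gain}
Let $100\sigma\le b\le1$. Suppose that $w=O_7(\tau^{-1+\sigma})$, that $\Box w=O_1(\tau^{-2+\sigma}\jb q^{-2})$ for $r\le t$, and that $\|\partial w(t)\|_{L^2}=O(t^{-b})$. Then $\partial w=O_2(\tau^{-1-b/7})$ everywhere, and $w=O_1(\tau^{-1-b/20})$ for $r\le t$.
\end{lemma}

\begin{proof}
View $f=t\,\partial w$ as a function of $(\log t,q,\omega)$. On boxes of unit size in $\cW$ we have $\|f\|_{L^2}\lesssim t^{-b}$ and $\|f\|_{C^6}\lesssim t^\sigma$. The Gagliardo--Nirenberg inequality in four dimensions gives $\|f\|_{C^2}\lesssim\|f\|_{L^2}^{1/2}\|f\|_{C^6}^{1/2}$. In $\cW'$ we thus have the two bounds
\[
\partial w=O_2(t^{-1-b/2+\sigma/2}\jb q^2),\qquad\partial w=O_2(t^{-1+\sigma}\jb q^{-1}).
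\]
Their geometric mean with weights $1/3$ and $2/3$ gives the first claim. Outside $\cW'$ it follows from \eqref{Z1}.

Since $t\Box=-S\partial_0+\sum_i\Omega_{0i}\partial_i$, we deduce that $\Box w=O_1(\tau^{-2-b/7})$ for $r\le t$. The geometric mean of this bound and the hypothesis is $\Box w=O_1(\tau^{-2-b/14+\sigma/2}\jb q^{-1})$. Lemma \ref{lin}(c),(d), applied to $w$ and $Zw$, gives the second claim.
\end{proof}

Let $w=u-u'$ and $b=K\delta$. Lemma \ref{gain} applies with $\sigma=2\delta$, and it gives
\[
|\partial^2w|\lesssim_w\min\big(\tau^{-1-b/7},\ \tau^{-1+\delta}\jb q^{-2}\big)\le\tau^{-1-b/56+\delta}\jb q^{-7/4}.
\]
Let $\rho$ be associated with $u$ by Proposition \ref{char}. If $K$ is large, the last bound shows that there is $T_0$ such that $u'=u-w$ satisfies \eqref{A3}, with this same $\rho$, for $t\ge T_0$. Since
\[
g^{\alpha\beta}(u)\partial_\alpha\partial_\beta w=\big(g^{\alpha\beta}(u')-g^{\alpha\beta}(u)\big)\partial_\alpha\partial_\beta u',
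\]
the inequality \eqref{lineq} holds for $t\ge T_0$ with $F=0$.

Take the sign $-$ and $p=0$. The contribution of $r\ge T$ to $\|w(T)\|_-$ is $O(T^{-b})$ by hypothesis. For $r\le T$, Lemma \ref{gain} and \eqref{Z1} give $|w|+\jb q|\partial w|\lesssim_wT^{-1-b/20}$. Therefore $\|w(T)\|_-\lesssim_wT^{\delta/2-b/20}$. By Lemma \ref{energy}, for $T_0\le t\le T$,
\[
\|w(t)\|_-\lesssim_wT^{C\delta-b/20},
\]
where $C$ is independent of $K$. For large $K$ the right side tends to zero as $T\to\infty$. So $w=0$ for $t\ge T_0$, and local uniqueness gives $w=0$ for all $t\ge0$. \qed

\subsection{Equivalent scattering data}
The following analogue of the gauge independence in \cite{Y2} shows that a solution determines $A$ up to the origin of the label $a$.

\begin{proposition}\label{gauge}
If $(A,d),(A',d')\in\cA(10,\delta,\e)$ are equivalent, then for each $\omega$ there is $c(\omega)\in\R$ such that $A(a,\omega)=A'(a+c(\omega),\omega)$ for all $a$.
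\end{proposition}

\begin{proof}
By \eqref{app}, Lemma \ref{gain} applies to $u_{A,d}-u_{A',d'}$ with $b=1/4$. It yields
\[
|\cU-\cU'|\lesssim t^{-1/80}\jb q,\qquad|\cU_q-\cU'_q|\lesssim t^{-1/80}\qquad\text{in }\cW.
\]
Fix $\omega$ and $a$. With $z,z'$ as in \eqref{defU}, define $a'(t)$ by $z'(t,a'(t))=z(t,a)$. Differentiating gives
\[
t\frac{da'}{dt}=\kappa\,t^{-\kappa A'}(\cU-\cU')(t,z(t,a))=O(t^{-1/90}).
\]
So $a'(t)$ has a limit $a'$, with $A(a)=A'(a')$ and $z(t,a)-z'(t,a')=O(t^{-1/100})$.

For two labels $a_1,a_2$, consider
\[
f(s)=\int_{a_1}^{a_2}e^{s\kappa A}\,da-\int_{a_1'}^{a_2'}e^{s\kappa A'}\,da .
\]
This is an entire function of exponential type $O(\e)$, and it is $O(e^{-s/100})$ as $s\to+\infty$. For small $\e$, the Phragm\'en--Lindel\"of principle forces $f\equiv0$. At $s=0$ we get $a_2'-a_1'=a_2-a_1$, so $a'-a$ is constant.
\end{proof}

\section{Proof of Theorem \ref{T4}: Growth Exponents}\label{S6}

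If $A\equiv0$, then $u_{A,d}=0$ and $\|\partial u(t)\|_{L^2}=O(t^{-1/4})$, so $u\equiv0$ by Theorem \ref{T3}. Hence $A\not\equiv0$. Since $\kappa$ is real analytic, its zero set is nowhere dense. It follows that $\kappa A\not\equiv0$, that is, $\lambda_++\lambda_->0$.

\smallskip
\emph{Step 1: The exponents.} Let $|\alpha|=k+1\le N-12$. By \eqref{T1a} and \eqref{Z2},
\[
\partial^\alpha u=\hat\omega^\alpha r^{-1}\partial_q^{k+1}\cU+O(t^{-2+C\delta})\quad\text{in }\cW,
\]
while $\partial^\alpha u=O(\tau^{-2+C\delta})$ outside $\cW$. These errors are $O(t^{-1/2+C\delta})$ in $L^2$ and $O(t^{-2+C\delta})$ in $L^\infty$, so they do not affect the claimed exponents.

Substitute $q=z(t,a)$, with $z$ as in \eqref{defU}. Then $dq=t^{\kappa A}da$ and $\cU_q\circ z=A$. For $k\ge1$,
\[
(\partial_q^{k+1}\cU)\circ z=t^{-k\kappa A}\,\Pi_k,\qquad\Pi_1=A_a,\qquad\Pi_{k+1}=\partial_a\Pi_k-k\kappa A_a(\log t)\,\Pi_k .
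\]
Thus $\Pi_k$ is a polynomial in $\log t$ with coefficients $O(\jb a^{-1})$, and its top term is $(k-1)!\,(-\kappa\log t)^{k-1}A_a^k$. We are reduced to the quantities
\[
\iint A^2t^{\kappa A}\,da\,d\omega,\qquad\iint\Pi_k^2\,t^{-(2k-1)\kappa A}\,da\,d\omega,\qquad\sup\,t^{-k\kappa A}|\Pi_k|,
\]
taken over the sets $\{|z(t,a)|\le t/2\}$. These sets contain any given compact set for large $t$. The upper bounds follow at once.

For the lower bounds, let $\lambda<\lambda_\pm$. Since $\kappa A\not\equiv0$ and $A\to0$ as $|a|\to\infty$, there is $\omega$ such that $\pm\kappa A(\cdot,\omega)$ is nonconstant and has supremum larger than $\lambda$. This remains true when $\lambda_\pm=0$. Hence there is a small box in $\R\times\Sp$ on which $\pm\kappa A>\lambda$, and on which $|A|$ and $|\kappa A_a|$ are bounded below. On this box $|\Pi_k|\gtrsim1$ for large $t$. Restricting to the box and letting $\lambda\uparrow\lambda_\pm$ gives the lower bounds.

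\smallskip
\emph{Step 2: Positivity of both exponents.} Assume the additional hypotheses of the theorem, and consider the points with $q=\sqrt t$ and $t$ large. By Kirchhoff's formula, the free wave with data $(u_0,u_1)$ is $O(t^{-3/2})$ there. By Lemma \ref{lin}(b), the Duhamel term is $O(t^{-3/2+C\delta})$. So \eqref{T1a} gives $\cU(t,\sqrt t,\omega)=O(t^{-1/2+C\delta})$.

From \eqref{defL} we have $\int_{\Sp}\Lambda\,d\omega=\int_{\Sp}\int_{-2t}^0A\,da\,d\omega$. Also $\int_{-\infty}^{-2t}A(t^{\kappa A}-1)\,da=O(t^{-1+C\delta})$. Let $a_*(t,\omega)\approx\sqrt t$ be the label of $q=\sqrt t$. Integrating \eqref{defU} over $\Sp$, we obtain
\[
\int_{\Sp}\int_{-2t}^{a_*(t,\omega)}A\,t^{\kappa A}\,da\,d\omega=O(t^{-1/2+C\delta}).
\]
If $\lambda_+$ or $\lambda_-$ were zero, then $\kappa A$, and hence $A$, would not change sign. Since $A\not\equiv0$, the left side would then have modulus $\gtrsim t^{-\delta}$, which is a contradiction. \qed

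\end{document}
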